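\documentclass[12pt,reqno]{amsart}
\numberwithin{equation}{section}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\BBox}{\operatorname{Box}}

\begin{document}

\title[Rigidity up to sparse sets of times]{Rigidity of commutative actions by toral automorphisms up to sparse sets of times}
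\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\bZ^r$, $r\geq3$, act on a torus $X$ by a Cartan action, and let $Y$ be a closed invariant subset of $X^k$, with $k$ arbitrary. We prove that the closure $Z$ of the rational points of $Y$ is a finite union of translated subtori, and that every orbit in $Y$ stays close to $Z$ outside a set of times of Assouad dimension less than one. Conversely, every subset of $\bZ^r$ of Assouad dimension less than one occurs, up to bounded distance, as such an exceptional set for some $k$. Thus every measure on $Y$ that is invariant under a single non-trivial element is carried by $Z$, and yet there are recurrent points with non-homogeneous orbit closure. The rigidity comes from a dichotomy for finite orbit segments, valid for all mixing diagonalizable actions of rank at least three, with no irreducibility or hyperbolicity assumption.
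\end{abstract}

\maketitle
{\small\tableofcontents}

\section{Introduction}

\subsection{Background}

Furstenberg \cite{F67} proved that every orbit of $\times2,\times3$ on the circle is finite or dense. Berend \cite{B83} found all commutative semigroups of toral endomorphisms with this property. For a group of automorphisms one needs rank at least two, total irreducibility, and hyperbolicity in every eigendirection. Wang \cite{W11} showed that, without hyperbolicity, the only new non-dense orbits come from rational points displaced in an isometric direction.

Without irreducibility, one might expect orbit closures to be \emph{homogeneous}, that is, finite unions of rational translates of subtori. Maucourant \cite{M10} showed that this can fail in every rank. There are positive results on Hausdorff dimension \cite{MP99} and on measures of positive entropy \cite{EL22}, but orbit closures have remained poorly understood; see \cite[\S3]{L22}. The result closest to ours is due to Lindenstrauss and Wang.

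\begin{theorem}[\cite{LW12}]
Let $\alpha$ be a Cartan action of $\bZ^r$ on a torus $X$ that contains a totally irreducible element. If $r\geq3$, every closed invariant subset of $X^2$ is homogeneous. If $r=2$, there is a non-homogeneous orbit closure in $X^2$.
\end{theorem}

Yu \cite{Y20} has a related result for $\times2,\times3,\times5$ on $\bT^2$. In this paper we treat all powers $X^k$, and reducible actions in general. Homogeneity fails for these, and we determine how far an orbit can stray from the homogeneous part of its closure.

\subsection{Notations}

Let $\alpha:n\mapsto\alpha^n$ be an action of $\bZ^r$ on $X=\bT^d$ by automorphisms. We always assume:
\begin{itemize}
\item[(A1)] the matrices $\alpha^n$ are diagonalizable over $\bC$;
\item[(A2)] $\alpha^n$ is ergodic for every $n\neq0$.
\end{itemize}
These conditions pass to powers $X^k$, invariant subtori and quotients. The common eigenvalues are homomorphisms $z:\bZ^r\to\bC^\times$, and (A2) says that each is injective. The \emph{Lyapunov functionals} $\lambda_z=\log|z|$ extend linearly to $\bR^r$. Let $V_0\subset\bR^d$ be the sum of the eigenspaces with $\lambda_z=0$. The action is \emph{expansive} if $V_0=0$.

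A non-empty set of non-zero Lyapunov functionals is \emph{balanced} if some combination of them with positive coefficients vanishes. Let $p=p(\alpha)\leq r-1$ be the largest dimension of the common kernel of a balanced set. It is the same for $X$ and $X^k$.

A \emph{Cartan action} is a faithful irreducible action whose rank is that of the unit group of the associated number field. For $r\geq2$ it has $r+1$ Lyapunov functionals, and their only linear relation is the product formula. So it is expansive and has $p=0$.

\begin{definition}
A set $E\subset\bZ^r$ is \emph{$s$-sparse} if there is $C$ such that, for all $R\geq D\geq1$, the part of $E$ in any ball of radius $R$ is covered by $C(R/D)^s$ balls of radius $D$.
\end{definition}

The infimum of such $s$ is the Assouad dimension of $E$. An $s$-sparse set has $O(R^s)$ points in a ball of radius $R$. For $y\in X$ and $U\subset X$ we write
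\[E(y,U)=\{n\in\bZ^r:\alpha^ny\notin U\}.\]
The letters $c$ and $C$ denote small and large positive constants, which may change from line to line. Balls $B(t,\rho)$ are open, and $e(x)=e^{2\pi ix}$.

\subsection{The main results}

\begin{theorem}\label{structure}
Let $r\geq3$ and let $\alpha$ be expansive. Let $Y\subset X$ be closed and invariant, and let $Z$ be the closure of the set of rational points of $Y$.
\begin{enumerate}
\item[(i)] $Z$ is homogeneous.
\item[(ii)] For every $y\in Y$ and every neighbourhood $U$ of $Z$, the set $E(y,U)$ is $s$-sparse, with a constant independent of $y$. If $p=0$, this holds with some $s<1$ depending only on $\alpha$ and $Y$. If $p\geq1$, it holds with every $s>p$.
\end{enumerate}
\end{theorem}

So when $p=0$, only $O(R^{1-\kappa})$ of the roughly $R^r$ points of an orbit segment are away from $Z$. The next theorem shows that the exceptional times obey no other restriction.

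\begin{theorem}\label{converse}
Let $\alpha$ be irreducible, and let $E\subset\bZ^r$ be non-empty and $s$-sparse for some $s<1$. Then there are $k$ and $y\in X^k$ with the following property. If $Z$ is the closure of the set of rational points in the orbit closure of $y$, then $E(y,U)$ is at finite Hausdorff distance from $E$ for some neighbourhood $U$ of $Z$.
\end{theorem}

\begin{corollary}\label{cartan}
Let $\alpha$ be a Cartan action of rank $r\geq3$ on $X$.
\begin{enumerate}
\item[(i)] Up to finite Hausdorff distance, the non-empty sets $E(y,U)$ that arise in Theorem \ref{structure} from the powers $X^k$ are exactly the non-empty subsets of $\bZ^r$ of Assouad dimension less than one.
\item[(ii)] If $Y\subset X^k$ is closed and invariant, then every probability measure on $Y$ that is invariant under a single $\alpha^n$, $n\neq0$, is carried by the homogeneous set $Z$.
\item[(iii)] For some $k$, there is a recurrent point of $X^k$ whose orbit closure is not homogeneous.
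\end{enumerate}
\end{corollary}

Theorem \ref{structure} is deduced from a statement about finite orbit segments, which needs no hyperbolicity.

\begin{theorem}\label{dichotomy}
Let $r\geq3$ and $\epsilon>0$. There is a nowhere dense set $Z_\epsilon\subset X$ which is a finite union of sets
\[x_*+H+\{v\in V_0:|v|\leq C\},\]
where $x_*$ is rational and $H$ is a proper subtorus invariant under a finite-index subgroup, such that the following holds. For all $x\in X$ and $R\geq h\geq1$, either
\begin{enumerate}
\item[(i)] $\{\alpha^nx:|n|<2R\}$ is $\epsilon$-dense in $X$; or
\item[(ii)] the set of $n$ with $|n|<R$ and $\dist(\alpha^nx,Z_\epsilon)\geq e^{-h}$ is covered by $C(R/h)^s$ balls of radius $h$.
\end{enumerate}
If $p=0$, this holds with some $s<1$ depending on $\alpha$ and $\epsilon$. If $p\geq1$, it holds with every $s>p$. The constant $C$ depends only on $\alpha,\epsilon,s$.
\end{theorem}

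\subsection{Sharpness and limits}

The exponent $p$ cannot be lowered either. Let $J$ be a balanced set whose common kernel $P$ has dimension $p$. Take $y=(v_\lambda)_{\lambda\in J}\in X^{|J|}$, where $v_\lambda\neq0$ is a short vector with Lyapunov functional $\lambda$. For $n$ near $P$, all coordinates of $\alpha^ny$ stay away from $0$. For $n$ far from $P$, one of them is close to $0$. So every rational point in the orbit closure has a zero coordinate, and $E(y,U)$ is at finite distance from $P$ for a suitable $U$.

We do not prove the rigidity statements in rank two or for non-diagonalizable actions. The constants are ineffective. For $k=2$ the conclusion $Y=Z$ of \cite{LW12} is stronger than ours, but Theorem \ref{converse} shows that it fails for large $k$ in every rank.

\subsection{Strategy}

The times at which an orbit is near a given subtorus form disjoint convex polyhedra, which we call cells. Section \ref{s:cells} shows, by the Subspace Theorem, that the diameters of the large cells in a ball add up to at most a constant times its radius. This linear bound is the source of the critical dimension one. It also shows that cells cannot cover a plane. A Lyapunov hyperplane contains a plane when $r\geq3$, and this is the only use of the rank assumption. Sections \ref{s:sums} and \ref{s:rich} show that a proper closed invariant set must produce large cells at all scales. Section \ref{s:interp} contains the construction behind Theorem \ref{converse}.

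Several ideas are borrowed. Differences of nearby points, and the isometric action along a Lyapunov hyperplane, are used as in \cite{F67,B83,W11,LW12}. The passage from positive dimension to density follows the pattern of Host \cite{H95} and of Bourgain, Lindenstrauss, Michel and Venkatesh \cite{BLMV09}. The new difficulty there is that it must be carried out at times which avoid the cells. The degree of a subspace in Lemma \ref{linear} comes from Faltings and W\"ustholz \cite{FW94}, and the treatment of the exceptional subspace is close to \cite[\S15]{EF13}. The rescaling in Lemma \ref{tangent} is a form of Furstenberg's microsets \cite{F08}. In Section \ref{s:interp}, unit equations are used as by Schmidt and Ward \cite{SW93}, and sharing the times among several coordinates is Maucourant's idea. For recent irregular orbits in spaces of lattices, obtained differently, see \cite{WW26}.

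\section{Cells}\label{s:cells}

\subsection{Number-theoretical description of the action}

In proving Theorems \ref{structure} and \ref{dichotomy} we may replace $\bZ^r$ by $N\bZ^r$. Indeed, one applies the result for the subgroup to finitely many translates of the point, covering $B(0,R)$ by boundedly many smaller balls. So we assume:
\begin{itemize}
\item[(A3)] the group generated by all the eigenvalues is torsion-free.
\end{itemize}

Each Galois orbit of eigenvalues gives a number field $K$, generated by the image of an injective homomorphism $\zeta:\bZ^r\to\cO_K^\times$. Let $\bZ^r$ act on $X_K=(K\otimes\bR)/\cO_K$ through $\zeta$. By (A1), $X$ and its quotients are isogenous to products of these tori. For an infinite place $v$ of $K$, let $|\cdot|_v$ be the usual absolute value on $K_v$, let $d_v=[K_v:\bR]$, and put $\lambda_v=\log|\zeta|_v$. The product formula and Dirichlet's Unit Theorem give
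\begin{equation}\label{product}
\sum_vd_v\lambda_v=0,\qquad\sum_v|\lambda_v(t)|\asymp|t|\quad(t\in\bR^r).
\end{equation}
A \emph{form} is a non-zero equivariant homomorphism $\pi:X\to X_K$. We use the same letter for its linear lift. There are countably many forms, and $\Pi$ always denotes a finite set of them.

Let $\Lambda$ be the set of functionals of norm one that are positive multiples of Lyapunov functionals. For $\lambda\in\Lambda$, the \emph{coarse Lyapunov subspace} $V_\lambda\subset\bR^d$ is the sum of the eigenspaces with $\lambda_z$ a positive multiple of $\lambda$. Put $\Gamma_\lambda=\bZ^r\cap\ker\lambda$ if $\ker\lambda$ is a rational hyperplane, and $\Gamma_\lambda=\bZ^r$ otherwise. Let
\[\cS_\lambda=\{n\in\Gamma_\lambda:|\lambda(n)|\leq b\}.\]
Here $b\geq\sqrt r$ is fixed so that every point of $\ker\lambda$ is within distance $b$ of $\cS_\lambda$. The maps $\alpha^n$, $n\in\cS_\lambda$, are uniformly bounded on $V_\lambda$.

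\begin{definition}
The \emph{cells} of $\xi\in X_K$ are the non-empty sets
\[\Delta(u)=\{t\in\bR^r:|u_v|_v\,e^{\lambda_v(t)}<\tfrac12\text{ for all }v\},\]
where $u\in K\otimes\bR$ is a lift of $\xi$. The \emph{$\Pi$-cells} of $x\in X$ are the cells of the points $\pi(x)$, $\pi\in\Pi$.
\end{definition}

Cells are open convex polyhedra, possibly unbounded. Distinct cells of $\xi$ are disjoint, since a non-zero algebraic integer has norm at least one. The cells of $\zeta(n)\xi$ are those of $\xi$ translated by $-n$. If $B(n,h)\subset\Delta(u)$, then the coordinates of $\zeta(n)u$ are at most $e^{-ch}$ at the places with $\lambda_v\neq0$. Conversely, if all its coordinates are less than $\frac12e^{-h}$, then $B(n,ch)\subset\Delta(u)$.

\subsection{The total size of the cells}

We use the Subspace Theorem in the following form \cite[\S7.2]{BG06}. For each infinite place $v$, let $L_{v,1},\dots,L_{v,m}$ be independent linear forms on $K^m$, and let $\epsilon>0$. Then the non-zero $\mathbf b\in\cO_K^m$ with
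\[\prod_v\prod_l|L_{v,l}(\mathbf b)|_v^{d_v}\leq\big(\max_{v,l}|b_l|_v\big)^{-\epsilon}\]
lie in finitely many proper subspaces of $K^m$.

\begin{lemma}\label{linear}
There is $C_0$ such that for every $\delta>0$ and all $R\geq R_0(\delta)$ the following holds. For every $\xi\in X_K$ and every ball $B$ of radius $R$,
\[\sum\diam(\Delta\cap B)\leq C_0R,\]
where the sum is over the cells $\Delta$ of $\xi$ with $\diam(\Delta\cap B)\geq\delta R$.
\end{lemma}

\begin{proof}
Let $C_0$ be large, and suppose that the statement fails for some $\delta$ along a sequence $R\to\infty$. We pass to subsequences freely. We may assume that $B\subset B(0,2R)$, and that a fixed number $N\leq C_0/\delta+1$ of cells $\Delta(u_1),\dots,\Delta(u_N)$ already violates the inequality. Choose $t_i,t_i'\in\Delta(u_i)\cap B$ with $\sum|t_i-t_i'|\geq C_0R$, and put
\[c_{iv}=\lim R^{-1}\max(\lambda_v(t_i),\lambda_v(t_i')).\]
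By \eqref{product}, $\sum_vd_v\max(\lambda_v(t),\lambda_v(t'))\geq c|t-t'|$. The $c_{iv}$ are bounded independently of $C_0$. So for large $C_0$,
\begin{equation}\label{positive}
\sum_vd_v\Big(\sum_ic_{iv}-\max_ic_{iv}\Big)>0.
\end{equation}

The numbers $a_i=u_i-u_1$ are distinct elements of $\cO_K$. Write $a=(a_i)$ and $L=\{f\in K^N:\sum f_i=0\}$. For $f\in L$ we have $f\cdot a=\sum f_iu_i$, and hence
\begin{equation}\label{small}
|f\cdot a|_v\leq e^{-R(w_v(f)+o(1))},\qquad w_v(f)=\min\{c_{iv}:f_i\neq0\}.
\end{equation}
By a diagonal argument, we may assume that for each $f\in L$ the number $f\cdot a$ is either eventually zero or eventually non-zero. The $f$ of the first kind form a subspace $L_0$, and $a$ is eventually orthogonal to all of $L_0$.

For a subspace $P\subset L$, let $w_v(P)$ be the maximum of $\sum_lw_v(f_l)$ over the bases $(f_l)$ of $P$. Put $\deg P=\sum_vd_vw_v(P)$. If $F_v(\tau)$ is the coordinate subspace $\{w_v\geq\tau\}$ and $\tau_0<\min c_{iv}$, then
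\[w_v(P)=\tau_0\dim P+\int_{\tau_0}^\infty\dim(P\cap F_v(\tau))\,d\tau.\]
It follows that $\deg(P+P')+\deg(P\cap P')\geq\deg P+\deg P'$. So there is a smallest subspace $P\subset L$ of maximal degree. The left side of \eqref{positive} equals $\deg L$, so $P\neq0$.

We claim that $P\not\subset L_0$. Otherwise fix one $a$ orthogonal to $P$, and $\beta\in K^\times$ with all $1+\beta a_i\neq0$. The diagonal matrix with entries $1+\beta a_i$ maps $P$ into $L$ and preserves degree and dimension. So it preserves $P$. Its entries are distinct, so $P$ is spanned by coordinate vectors. But $L$ contains no coordinate vector.

Thus $P'=P\cap L_0$ is a proper subspace of $P$, and $\deg P'<\deg P$. For each $v$, take a basis of $P$ adapted both to $P'$ and to the filtration $F_v$. Its members $f_{v,1},\dots,f_{v,m}$ outside $P'$ have total weight $w_v(P)-w_v(P')$. Fix integral vectors $f_1,\dots,f_m\in P$ that form a basis of $P/P'$, and let $\mathbf b=(f_l\cdot a)\in\cO_K^m$. The numbers $f_{v,l}\cdot a$ are independent linear forms in $\mathbf b$. By \eqref{small},
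\[\prod_v\prod_l|f_{v,l}\cdot a|_v^{d_v}\leq e^{-R(\deg P-\deg P'+o(1))},\]
while $\mathbf b$ is non-zero and has size $e^{O(R)}$. By the Subspace Theorem, some $f\in P\setminus P'$ has $f\cdot a=0$ infinitely often. Then $f\in L_0$, a contradiction.
\end{proof}

\subsection{Clear points}

\begin{definition}
Let $\Xi$ be a finite family of points of the tori $X_K$. A time $t\in\bR^r$ is \emph{$(\epsilon,\rho)$-clear} for $\Xi$ if every cell of a member of $\Xi$ that meets $B(t,\rho)$ has diameter at most $\epsilon\rho$. A point $x\in X$ is \emph{$(\Pi,\epsilon,\rho)$-clear} if the time $0$ is $(\epsilon,\rho)$-clear for $\{\pi(x):\pi\in\Pi\}$.
\end{definition}

The $(\Pi,\epsilon,\rho)$-clear points form a closed set. The point $\alpha^nx$ is clear exactly when the time $n$ is clear for $x$.

\begin{lemma}\label{clear}
Given $M$ and $0<\epsilon<1$, there are $\delta,\rho_0>0$, and for each $\theta>0$ a constant $c_\theta>0$, with the following property. Let $|\Xi|\leq M$. Let $Q\subset\bR^r$ be a cube of dimension $q\geq2$ and side $R\geq\rho_0$ such that every cell within distance $R$ of $Q$ has diameter at most $\delta R$. Let $\cS\subset\bZ^r$ come within distance $b$ of every point of $Q$.

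Then for every $W\in[\rho_0,R]$, some ball of radius $rW$ contains at least $c_\theta W^{q-\theta}$ points of $\cS$ that lie within distance $b$ of $Q$ and are $(\epsilon,\rho)$-clear for all $\rho\in[\rho_0,R/2]$.
\end{lemma}

\begin{proof}
Put $\epsilon'=\epsilon/2$ and let $\delta<\epsilon'$. Call a subcube of side $\ell$ \emph{good} if every cell within distance $\ell$ of it has diameter at most $\delta\ell$. Divide a good cube into $L^q$ equal subcubes. For each cell $\Delta$ within distance $\ell$ of the cube with $\diam\Delta>\delta\ell/L$, discard the subcubes within distance $\max(\ell/L,\diam\Delta/\epsilon')$ of $\Delta$. The remaining subcubes are good.

For $\ell\geq\ell_0(\delta,L)$, Lemma \ref{linear} shows that these cells have total diameter $O(M\ell)$. So there are $O(ML/\delta)$ of them. As $q\geq2$, the discarded volume is
\[\ll\ell^{q-2}\sum_\Delta\Big(\frac{(\diam\Delta)^2}{\epsilon^2}+\frac{\ell^2}{L^2}\Big)\ll M\ell^q\Big(\frac{\delta}{\epsilon^2}+\frac1{\delta L}\Big).\]
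Choose $\delta$, and then $L_0$, so that at most half the volume is discarded for every $L\geq L_0$. Let $\rho_0=\max(\ell_0(\delta,L_0),b)$.

Given $\theta$, take $L\geq L_0$ with $L^\theta\geq2$. Starting from $Q$, subdivide by $L$ while the side is at least $\max(\ell_0(\delta,L),\rho_0)$, and then by $L_0$ while it is at least $\rho_0$. The second phase has $O_\theta(1)$ steps. So in each surviving cube of side $\ell$, a set of volume $\gg_\theta\ell^{q-\theta}$ survives to the end. There is such a cube with $W/L\leq\ell\leq W$.

Let $t$ survive, and let $\rho\in[\rho_0,R]$. Choose consecutive sides $\ell'<\rho\leq\ell$. Suppose that a cell $\Delta$ meets $B(t,\rho)$ and has $\diam\Delta>\epsilon'\rho$. It was considered at the step from $\ell$ to $\ell'$, so $\dist(t,\Delta)\geq\diam\Delta/\epsilon'>\rho$, which is absurd. Thus $t$ is $(\epsilon',\rho)$-clear. A point of $\cS$ within distance $b$ of $t$ is then $(\epsilon,\rho)$-clear for $\rho\in[\rho_0,R/2]$. Each point of $\cS$ accounts for bounded volume, and the lemma follows.
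\end{proof}

\subsection{Times that avoid the cells}

A \emph{block} of $x$ is an intersection of $\Pi$-cells of $x$. It involves at most $|\Pi|$ cells. The next lemma shows that if large blocks occur at all scales, then they cover everything except a set of very small dimension.

\begin{lemma}\label{tangent}
Fix $\Pi$ and $\delta,\rho_0>0$. Let $\mathcal B$ be a family of blocks of a point $x$. Suppose that every ball of radius $\rho\geq\rho_0$ in $B(0,2R)$ meets a member of $\mathcal B$ of diameter at least $\delta\rho$. Then for $1\leq h\leq R$, the set
\[\{t\in B(0,R):B(t,h)\text{ lies in no member of }\mathcal B\}\]
is covered by $C(R/h)^s$ balls of radius $h$. This holds with some $s<1$ if $p=0$, and with every $s>p$ if $p\geq1$. Neither $s$ nor $C$ depends on $x,\mathcal B,R,h$.
\end{lemma}

\begin{proof}
Suppose not. Put $s_j=1-1/j$ and $s=1$ if $p=0$, and $s_j=s$ otherwise. In both cases $s\geq1$ and $s>p$. For each $j$ there is a counterexample in which the displayed set has an $h_j$-separated subset $F_j$ with $|F_j|\geq j(R_j/h_j)^{s_j}$.

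Among the closed balls $B$ centred in $F_j$ with radius $\rho\in[h_j,2R_j]$, let $B_j$ maximize $|F_j\cap B|(h_j/\rho)^{s_j}$. The maximum tends to infinity, so the radius $\rho_j$ of $B_j$ satisfies $\rho_j/h_j\to\infty$. Translate and rescale so that $B_j$ becomes the unit ball. Along a subsequence, the normalized counting measures on $F_j\cap B_j$ converge to a probability measure $\mu$. By maximality,
\begin{equation}\label{frostman}
\mu(B(t,\rho))\leq C\rho^s\qquad\text{for all }t,\rho.
\end{equation}

For a rescaled $\Pi$-cell $\Delta$ put $\ell(\Delta)=\diam(\Delta\cap B(0,3))$. List the cells meeting $B(0,3)$ by decreasing $\ell$, and mark a point of each in $B(0,3)$. Pass to a subsequence along which, for each $i$, the data of the $i$-th cell converge. Its size tends to $\ell_i$, its marked point to $t_i$, and its defining inequalities to those of a closed polyhedron
\[\Delta_i=\{t:\lambda_v(t)\leq c_{iv}\text{ for all }v\text{ with }\lambda_v\neq0\},\qquad c_{iv}\in\bR\cup\{+\infty\}.\]
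We keep only the $i$ with $\ell_i>0$. By Lemma \ref{linear}, $\sum\ell_i<\infty$, and for each $\eta>0$ the number of cells with $\ell\geq\eta$ stays bounded. By \eqref{frostman} and the Borel--Cantelli lemma, $\mu$-almost every $t$ has the following property: for each $A$, only finitely many $i$ satisfy $|t-t_i|\leq A\ell_i$.

Fix such a $t$ in the support of $\mu$. Let $J$ be the set of functionals $\lambda_v$ such that $t\in\Delta_i$ and $\lambda_v(t)=c_{iv}$ for some $i$. We claim that $J$ contains a balanced set. If it does not, Gordan's theorem gives a unit vector $\omega$ on which all members of $J$ are positive. Then for some $\eta>0$ and all $\rho>0$, the closed ball $B_\rho$ of radius $\eta\rho$ about $t+\rho\omega$ misses every $\Delta_i$ that has $t$ on its boundary.

Let $\rho$ be small. For large $j$, the hypothesis gives a block that meets $B_\rho$ and has diameter at least $\delta\eta\rho$. Along a subsequence its cells have fixed indices $i$. Each of these $\Delta_i$ meets $B_\rho$ and has $\ell_i\geq\delta\eta\rho$. So $|t-t_i|\leq A\ell_i$, with $A$ independent of $\rho$. Only finitely many $i$ satisfy this. For small $\rho$, therefore, all these $\Delta_i$ contain $t$, and necessarily in their interiors. Then the block contains a fixed ball about $t$ for large $j$. This is impossible, because $t$ is a limit of points of $F_j$ and $h_j/\rho_j\to0$.

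So almost every $t$ lies in an intersection of hyperplanes $\{\lambda_v=c_{iv}\}$ whose functionals form a balanced set. There are countably many such intersections, each of dimension at most $p<s$. By \eqref{frostman} they are $\mu$-null, a contradiction.
\end{proof}

\section{Exponential sums along a Lyapunov hyperplane}\label{s:sums}

Fix $\lambda\in\Lambda$, and let $r\geq2$. Let $z_1,\dots,z_m$ be the distinct restrictions to $\Gamma_\lambda$ of the eigenvalues on $V_\lambda$. For $f=\sum c_iz_i$ put $\|f\|=\max|c_i|$. If $\chi\in\bZ^d$ and $w\in V_\lambda$, then $n\mapsto\langle\chi,\alpha^nw\rangle$ is such a function on $\Gamma_\lambda$. We denote its norm by $\|w\|_\chi$.

We use two classical estimates. The first is Baker's theorem \cite[Theorem 3.1]{Ba75}. For a homomorphism $z:\bZ^r\to\bC^\times$ with algebraic values, there is $C$ such that
\begin{equation}\label{baker}
|z(n)-1|\geq(2+|n|)^{-C}\qquad\text{whenever }z(n)\neq1.
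\end{equation}
The second is Weyl's inequality \cite[Proposition 4.3]{GT12}. Suppose that a real polynomial $P(k)=\sum_{j\leq J}\beta_jk^j$ satisfies $|\sum_{k=1}^Ne(P(k))|\geq\eta N$, where $0<\eta<\frac12$. Then there is an integer $q$ with
\begin{equation}\label{weyl}
1\leq q\leq\eta^{-C_J},\qquad\dist(q\beta_j,\bZ)\leq\eta^{-C_J}N^{-j}\quad(1\leq j\leq J).
\end{equation}

\begin{lemma}\label{sublevel}
For each $b'$ there is $C$ such that, for $0<\eta<\frac12$, $W\geq\eta^{-C}$, $t\in\bR^r$ and $f\neq0$,
\[\#\{n\in\Gamma_\lambda:|\lambda(n)|\leq b',\ |n-t|\leq W,\ |f(n)|\leq\eta^C\|f\|\}\leq\eta W^{r-1}.\]
\end{lemma}

\begin{proof}
We use induction on the number of terms of $f$. For one term the set is empty. Otherwise, say that $|c_1|=\|f\|$ and $c_2\neq0$. Suppose that the set, call it $F$, has more than $\eta W^{r-1}$ elements.

By (A3), the kernel of $z_1/z_2$ has infinite index in $\Gamma_\lambda$. By the definition of $\Gamma_\lambda$, its real span therefore does not contain $\ker\lambda$. Choose $u\in\ker\lambda$ at distance more than $2b$ from this span. Choose $h_l\in\cS_\lambda$ within distance $b$ of $lu$, for $1\leq l\leq C_1/\eta$. The translates $F-h_l$ all lie in a set of $O(W^{r-1})$ points. If $C_1$ is large, the Cauchy--Schwarz inequality shows that two of them share $\gg\eta^2W^{r-1}$ points.

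This gives $h$ with $|h|\ll1/\eta$, $|\lambda(h)|\leq2b$ and $z_1(h)\neq z_2(h)$, and $\gg\eta^2W^{r-1}$ points $n\in F$ with $n+h\in F$. The function $f_1(n)=f(n+h)-z_2(h)f(n)$ has fewer terms than $f$. By \eqref{baker}, $\|f_1\|\geq\eta^{O(1)}\|f\|$, while $|f_1(n)|\ll\eta^C\|f\|$ at these points. For large $C$ this contradicts the inductive hypothesis.
\end{proof}

\begin{proposition}\label{fourier}
Given $\chi\in\bZ^d$ and $A,\kappa>0$, there is $c>0$ such that the following holds for large $W$. Let $\sigma$ be a probability measure on $\{w\in V_\lambda:|w|\leq W^A\}$ such that
\[\sigma\{w':\|w'-w\|_\chi\leq W^\kappa\}\leq W^{-\kappa}\qquad\text{for all }w.\]
Then for every $t\in\bR^r$,
\[\sum_{n\in\cS_\lambda\cap B(t,rW)}\Big|\int e(\langle\chi,\alpha^nw\rangle)\,d\sigma(w)\Big|^2\leq W^{r-1-c}.\]
\end{proposition}

\begin{proof}
Let $\delta=W^{-\gamma}$, with $\gamma>0$ small, and let $N=\lfloor\delta^{-1/2}\rfloor$. The pigeonhole principle on $\cS_\lambda$ gives a non-zero $g\in\Gamma_\lambda$ with $|g|\leq\delta^{-2m-1}$ and $|z_i(g)-1|\leq\delta$ for all $i$. Let $D_i$ be the principal logarithm of $z_i(g)$. By (A2) and \eqref{baker},
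\[\delta^B\leq|D_i|\leq2\delta,\]
where $B$ is an integer independent of $\gamma$. For small $\gamma$ we have $N|g|\leq W$ and $N|\lambda(g)|\leq1$.

Let $\Omega=\{n\in\Gamma_\lambda:|\lambda(n)|\leq b+1,\ |n-t|\leq(r+1)W\}$. The terms of our sum are non-negative. So it is at most the sum over $n\in\Omega$ of the average of the terms at $n+kg$, $1\leq k\leq N$. Expand the square. The pairs with $\|w-w'\|_\chi\leq W^\kappa$ contribute $O(W^{r-1-\kappa})$. It remains to prove that
\begin{equation}\label{goal}
\sum_{n\in\Omega}\Big|\frac1N\sum_{k=1}^Ne(f(n+kg))\Big|\leq W^{r-1-c}
\end{equation}
for real-valued $f=\sum c_iz_i$ with $W^\kappa\leq\|f\|\leq W^{A+1}$.

Put $a_j=\max_i|c_iD_i^j|$, so that $\delta^Ba_j\leq a_{j+1}\leq2\delta a_j$. Let $j$ be the least index with $a_j\leq\delta$. Then $a_j\geq\delta^{B+1}$. If $\gamma$ is small in terms of $\kappa$ and $B$, then $j\geq2B+7$. For a suitable $J=J(A,\gamma)$ we have $j\leq J$, and for $k\leq N$ the function
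\[f(n+kg)=\sum_ic_iz_i(n)e^{kD_i}\]
differs by at most $\delta$ from its Taylor polynomial in $k$ of degree $J$. This polynomial is real. Its $j$-th coefficient is $\beta_j=\frac1{j!}\sum_ic_iD_i^jz_i(n)$. By Lemma \ref{sublevel},
\[\delta^{B+2}\ll|\beta_j|\ll\delta\]
for all but $O(\delta^cW^{r-1})$ of the $n\in\Omega$.

Take such an $n$, and suppose that the average over $k$ for the Taylor polynomial has modulus at least $\delta^{1/(2C_J)}$. Then \eqref{weyl} gives $q\leq\delta^{-1/2}$. Since $q|\beta_j|<\frac12$, it follows that $|\beta_j|\leq\delta^{-1/2}N^{-j}\ll\delta^{B+3}$. This is a contradiction, and \eqref{goal} follows.
\end{proof}

\section{Invariant sets that contain clear points}\label{s:rich}

Call a closed invariant set $Y\subset X$ \emph{rich} if, for all $\Pi$ and $\epsilon>0$, it contains $(\Pi,\epsilon,\rho)$-clear points with $\rho$ arbitrarily large. This section proves the following.

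\begin{proposition}\label{rich}
If $r\geq3$ and $Y$ is rich, then $Y=X$.
\end{proposition}

Throughout the section, $r\geq3$, $X\neq0$ and $Y$ is rich.

\subsection{Exponentially many clear points}

\begin{lemma}\label{many}
There is $C_1$ with the following property. For all $\Pi$ and $\epsilon$, there are arbitrarily large $T$ and sets $A\subset Y$ with $|A|\geq e^{T/2}$ such that:
\begin{enumerate}
\item[(i)] the points of $A$ are $(\Pi,\epsilon,\rho)$-clear for all $\rho\in[T,T^2]$;
\item[(ii)] no two points of $A$ differ by a vector $w+w_0$ with $|w|\leq e^{-C_1T}$, $w_0\in V_0$ and $|w_0|\leq1/T$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a form $\pi_0:X\to X_K$. Let $\delta,\rho_0$ be given by Lemma \ref{clear} for $2|\Pi|$ points and $\epsilon$. Let $\epsilon_1$ be a small multiple of $\delta$, and let $\delta_1,\rho_1$ be given by the same lemma for $|\Pi|$ points and $\epsilon_1$. Let $S_0\geq\rho_1$ be large.

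\medskip\noindent{\bf Step 1.} We find two nearby clear points. There is $J$ such that, among any $J$ points of $X_K$, two have a difference with a cell containing $B(0,S_0)$. Fix $W\geq\rho_1$ with $c_{1/2}W^{r-1/2}\geq J$, and put
\[\Pi'=\Pi\cup\{(\zeta(m)-1)\pi_0:0<|m|\leq2rW\}.\]
Take a $(\Pi',\delta',R)$-clear point $y_0\in Y$, with $\delta'$ very small and $R$ very large. Apply Lemma \ref{clear} to the $\Pi$-cells of $y_0$ and an $r$-dimensional cube of side $R/(2r)$ centred at $0$. It gives $J$ lattice points in a ball of radius $rW$, each $(\epsilon_1,\rho)$-clear for $\rho_1\leq\rho\leq R/(4r)$.

For two of them, $n$ and $n'$, the points $x=\alpha^ny_0$ and $y=\alpha^{n'}y_0$ are such that $\pi_0(y-x)$ has a cell $\Delta(u)\supset B(0,S_0)$. Since $\pi_0(y-x)=(\zeta(n'-n)-1)\pi_0(x)$, this cell is a translate of a $\Pi'$-cell of $y_0$ that contains $n$. So its diameter is at most $\delta'R$. Let $S$ be the distance from $0$ to its boundary. Then $S_0\leq S\leq\delta'R$, and so $x$ and $y$ are $(\Pi,\epsilon_1,3S)$-clear.

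\medskip\noindent{\bf Step 2.} We move along a facet of $\Delta(u)$. Project $\partial\Delta(u)\cap B(0,2S)$ along the direction of the boundary point nearest to $0$. The image contains a disc of radius $S$. The facets are convex and bounded in number. So one of them, belonging to a place $v$ say, contains an $(r-1)$-dimensional cube $Q\subset B(0,2S)$ of side $cS$.

By the choice of $\epsilon_1$, Lemma \ref{clear} applies to $Q$ and the $\Pi$-cells of $x$ and $y$; here we use $r-1\geq2$. It gives $\gg S^{3/2}$ lattice points $m$ within distance $b$ of $Q$ such that $\alpha^mx$ and $\alpha^my$ are $(\Pi,\epsilon,\rho)$-clear for $\rho_0\leq\rho\leq cS$.

For these $m$, the vectors $\zeta(m)u$ are bounded, and their $v$-coordinates are bounded away from $0$. By \eqref{baker}, these coordinates are $S^{-C}$-separated. Keeping a fixed proportion of the $m$, we may assume that any two of the vectors $\zeta(m)u$ differ by less than $\frac12$ in each coordinate.

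Put $T=\log S$, and let $C_1$ be large. Let $\mathcal K$ be the set of vectors in (ii). Suppose that $\alpha^mx-\alpha^{m'}x$ and $\alpha^my-\alpha^{m'}y$ are both represented by vectors in $2\mathcal K$. Then $\zeta(m)u-\zeta(m')u$ is congruent modulo $\cO_K$ to an element of $\pi_0(4\mathcal K)$. Both have all coordinates less than $\frac12$, so they are equal. Comparing $v$-coordinates, on which $\pi_0(V_0)$ vanishes, gives $m=m'$.

Now take maximal subsets of $\{\alpha^mx\}$ and of $\{\alpha^my\}$ that satisfy (ii). By what we have just shown, the product of their sizes is $\gg S^{3/2}$. The larger one serves as $A$.
\end{proof}

\subsection{Passing to a coarse Lyapunov subspace}

\begin{definition}
Let $\lambda\in\Lambda$, and let $H$ be a $\Gamma_\lambda$-invariant subtorus. A \emph{fan along $H$} consists of numbers $W_j\to\infty$ and $R_j$ with $W_j=o(R_j)$, finite sets $A_j\subset Y$, points $x_j\in A_j$, and maps $w_j:A_j\to V_\lambda\cap\Lie H$, such that:
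\begin{itemize}
\item[(F1)] for all $\Pi$ and $\epsilon$, every point of $A_j$ is $(\Pi,\epsilon,R_j)$-clear once $j$ is large;
\item[(F2)] $\dist\big(\alpha^na,\alpha^n(x_j+w_j(a))\big)\to0$, uniformly in $a\in A_j$ and $n\in\cS_\lambda\cap B(0,R_j)$;
\item[(F3)] the distribution $\sigma_j$ of $w_j(a)$, for uniform $a\in A_j$, is supported in the ball of radius $W_j^C$ and gives every unit ball mass at most $W_j^{-\kappa}$, for some fixed $C,\kappa>0$.
\end{itemize}
\end{definition}

\begin{lemma}\label{fan}
For some $\lambda\in\Lambda$ there is a fan along $X$.
\end{lemma}

\begin{proof}
Take $A$ and $T$ from Lemma \ref{many}. Put $W=\sqrt T$ and $\tau=\log W$. Write $\lambda_z=a_z\mu$ with $\mu\in\Lambda$ and $a_z>0$, when $\lambda_z\neq0$. Let $w_0$ and $w_z$ denote the components of a vector in $V_0$ and in the other eigenspaces. For $\mathbf c=(c_\mu)_{\mu\in\Lambda}$ and a small constant $\theta>0$, let
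\[\BBox(\mathbf c)=\{w:|w_0|\leq e^{-\theta T},\ |w_z|\leq e^{-a_zc_\mu}\text{ whenever }\lambda_z=a_z\mu\}.\]
Let $M(\mathbf c)$ be the largest number of points of $A$ in a translate of this box.

If all $c_\mu$ equal $\theta T$, then $e^{O(\theta T)}$ translates cover $X$, so $M(\mathbf c)\geq e^{T/4}$. If all $c_\mu$ exceed $CT$, then $M(\mathbf c)=1$ by Lemma \ref{many}(ii). Pass from the first situation to the second by adding $\tau$ to the coordinates in cyclic order. This takes $O(T/\tau)$ steps. So at some step $\mathbf c\to\mathbf c'$, which changes the coordinate $\lambda$ say, we have
\[M(\mathbf c')\leq W^{-\kappa}M(\mathbf c),\]
with $\kappa>0$ depending only on $\alpha$. At this step all $c_\mu$ lie in $[\ell,\ell+\tau]$, for some $\ell\in[\theta T,CT]$.

Let $e_\lambda$ be the unit vector with $\lambda(e_\lambda)=1$, and let $n_*$ be a lattice point nearest to $(c_\lambda+\tau)e_\lambda$. For $\mu\neq\lambda$ we have $\mu(e_\lambda)<1$, and hence $\mu(n_*)\leq c_\mu-cT$. In $V_\lambda$, the box $\alpha^{n_*}\BBox(\mathbf c')$ has all sides comparable to $1$, and $\alpha^{n_*}\BBox(\mathbf c)$ has sides at most $W^C$. In the other directions both boxes have size at most $e^{-cT}$.

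Let $A'$ be the image under $\alpha^{n_*}$ of $M(\mathbf c)$ points of $A$ that lie in one translate of $\BBox(\mathbf c)$. Fix $x\in A'$, and let $w(a)$ be the $V_\lambda$-component of $a-x$. At most $O(W^{-\kappa})|A'|$ of the $w(a)$ lie in a unit ball. The other components of $a-x$ remain exponentially small under $\alpha^n$ for $|n|\leq R:=cT$, if $c$ is small. Since $|n_*|\ll T$, the points of $A'$ are $(\Pi,C\epsilon,R)$-clear.

Now let $\Pi$ increase to the set of all forms, let $\epsilon\to0$ and $T\to\infty$, and pass to a subsequence on which $\lambda$ is constant.
\end{proof}

\subsection{Existence of translated subtori}

For a subtorus $H$, put $Y_H=\{x\in X:x+H\subset Y\}$.

\begin{lemma}\label{coset}
There are $\lambda\in\Lambda$ and a $\Gamma_\lambda$-invariant subtorus $H\neq0$ such that, for all $\Pi$ and $\epsilon$ and all large $\rho$, the set $Y_H$ contains a $(\Pi,\epsilon,\rho)$-clear point.
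\end{lemma}

\begin{proof}
Take $\lambda$ from Lemma \ref{fan}, and a fan along a subtorus $H$ of least possible dimension. By (F3), $H\neq0$.

Let $\chi$ be a character that is non-trivial on $H$. We claim that, for some $\kappa>0$ and all large $j$, the measure $\sigma_j$ satisfies the hypothesis of Proposition \ref{fourier} with $W=W_j$. Let $H'$ be the largest subtorus of $H$ on which all $\chi\circ\alpha^n$, $n\in\Gamma_\lambda$, are trivial. It is proper and $\Gamma_\lambda$-invariant. On $V_\lambda\cap\Lie H$, the seminorm $\|\cdot\|_\chi$ is comparable to the distance from $V'=V_\lambda\cap\Lie H'$.

If the claim fails, then along a subsequence a set of $\sigma_j$-mass $W_j^{-o(1)}$ lies within distance $W_j^{o(1)}$ of a translate of $V'$. Subdividing, we find a set of mass $W_j^{-o(1)}$ within distance $1/\log W_j$ of such a translate. Let $A_j'\subset A_j$ be the corresponding subset, and pick $x_j'\in A_j'$. Let $w_j'(a)$ be the orthogonal projection of $w_j(a)-w_j(x_j')$ to $V'$. Then (F1) and (F3) hold for these data. So does (F2), since $\cS_\lambda$ acts boundedly on $V_\lambda$. This is a fan along $H'$, contrary to minimality. The claim follows.

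Fix $\Pi$ and $\epsilon$, and let $\rho\geq\rho_0$, with $\rho_0$ from Lemma \ref{clear}. Fix a finite set of characters that are non-trivial on $H$, and let $c$ be an exponent in Proposition \ref{fourier} valid for all of them. By (F1), for large $j$, Lemma \ref{clear} applies to the $\Pi$-cells of $x_j$ and a cube in $\ker\lambda$ of side $R_j/(2r)$ centred at $0$. Take $\cS=\cS_\lambda$ and $\theta=c/3$. We obtain a ball of radius $rW_j$ containing $\gg W_j^{r-1-c/3}$ points $n\in\cS_\lambda\cap B(0,R_j)$ for which $\alpha^nx_j$ is $(\Pi,\epsilon,\rho)$-clear.

By Proposition \ref{fourier}, only $O(W_j^{r-1-c/2})$ points $n\in\cS_\lambda$ of this ball make one of the chosen Fourier coefficients of $\alpha^n\sigma_j$ exceed $W_j^{-c/4}$. So some clear time $n_j$ is not among them.

Note that $\rho_0$ does not depend on the chosen characters. We may therefore let their set increase slowly with $j$. The measures $\alpha^{n_j}\sigma_j$, projected to $X$, are supported on $H$, and so they converge to Haar measure on $H$. Any limit point $x$ of $\alpha^{n_j}x_j$ is $(\Pi,\epsilon,\rho)$-clear, and $x+H\subset Y$ by (F2).
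\end{proof}

\begin{proof}[Proof of Proposition \ref{rich}]
We use induction on $\dim X$, the case $X=0$ being trivial. Take $\lambda$ and $H$ from Lemma \ref{coset}, and let $\hat H$ be the smallest $\alpha$-invariant subtorus containing $H$. We show that $Y_{\hat H}$ is rich. If $\Gamma_\lambda=\bZ^r$, then $\hat H=H$ and there is nothing to prove.

Otherwise write $\bZ^r=\Gamma_\lambda\oplus\bZ g$. If $\chi$ is non-trivial on $\hat H$, then for some $w\in\Lie H$ the linear recurrence $l\mapsto\langle\chi,\alpha^{lg}w\rangle$ is not identically zero. By (A3), no ratio of two distinct roots of it is a root of unity. By the Skolem--Mahler--Lech theorem \cite{Le53}, such a recurrence has finitely many zeros. Hence $\alpha^nH\to\hat H$ in the Hausdorff metric as $|\lambda(n)|\to\infty$.

Fix $\Pi$, $\epsilon$ and a large $\rho$. Take a $(\Pi,\delta',R)$-clear point $x\in Y_H$, with $\delta'$ small and $R$ large. Apply Lemma \ref{clear} to a cube of side $cR$ in $B(0,R/2)$, at distance at least $cR$ from $\ker\lambda$. It gives $n$ with $|\lambda(n)|\gg R$ such that $\alpha^nx$ is $(\Pi,\epsilon,\rho)$-clear. We have $\alpha^nx+\alpha^nH\subset Y$. Letting $R\to\infty$, we obtain a $(\Pi,\epsilon,\rho)$-clear point of $Y_{\hat H}$.

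Forms on $X/\hat H$ are forms on $X$, so the image of $Y_{\hat H}$ in $X/\hat H$ is rich. By induction it is all of $X/\hat H$. Hence $Y=X$.
\end{proof}

\section{Interpolation along sparse sets of times}\label{s:interp}

In this section $\alpha$ is irreducible, and (A3) is not needed. We identify the dual group of $X$ with a subgroup of $\cO_K$, on which $\alpha^n$ acts by $\zeta(n)$. Fix $a\geq1$ such that $\alpha^n$ is $e^{a|n|}$-Lipschitz for all $n$.

Let $\mathsf H$ be the absolute Weil height. Evertse \cite[Theorem 1]{E84} proved that, for given $K$ and $m$, only finitely many points $(x_1:\dots:x_m)$ have coordinates in $\cO_K$ such that $\sum x_i=0$, no proper subsum vanishes, and
\begin{equation}\label{evertse}
\prod_i|N_{K/\bQ}(x_i)|^{1/[K:\bQ]}\leq\mathsf H(x_1:\dots:x_m)^{1/2}.
\end{equation}

\begin{lemma}\label{glue}
There is $\epsilon_0>0$ such that for every $N$ and all $h\geq h_0(N)$ the following holds. Let $t_1,\dots,t_N\in\bZ^r$ and $y_1,\dots,y_N\in X$ satisfy $|t_i-t_j|\geq Nh/\epsilon_0$ whenever $y_i\neq y_j$. Then there is $x\in X$ with $\dist(\alpha^{t_i}x,\alpha^{t_i}y_i)\leq e^{-h}$ for all $i$.
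\end{lemma}

\begin{proof}
Let $G=\{(\alpha^{t_i}x)_i:x\in X\}\subset\bT^{dN}$, let $\mathbf y=(\alpha^{t_i}y_i)_i$, and let $Q=\lceil e^{3h}\rceil$. We first show that every character $(\xi_i)$ with frequencies at most $Q$ that is trivial on $G$ is trivial at $\mathbf y$.

Triviality on $G$ means that $\sum\xi_i\zeta(t_i)=0$. Split the non-zero terms into minimal vanishing subsums. Suppose that one of them contains indices $i,j$ with $y_i\neq y_j$. By \eqref{product}, it defines a projective point of height at least $\exp(cNh/\epsilon_0-Ch)$. The left side of \eqref{evertse} is at most $\exp(CNh)$. For small $\epsilon_0$ and large $h$, this contradicts Evertse's theorem. So $y_i$ is constant on each subsum, and the character is trivial at $\mathbf y$.

The function $\Phi(\mathbf u)=\prod_{l=1}^{dN}\cos^{2Q}(\pi u_l)$ has non-negative Fourier coefficients, frequencies at most $Q$, and constant term at least $(2Q+1)^{-dN}$. By the previous paragraph,
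\[\int_G\Phi(\mathbf g-\mathbf y)\,d\mathbf g\geq(2Q+1)^{-dN}.\]
So some $\mathbf g\in G$ is within distance $O_N(\sqrt{\log Q/Q})\leq e^{-h}$ of $\mathbf y$.
\end{proof}

\begin{proposition}\label{interp}
Given $s<1$ and $C$, there are $M\geq1$ and $\rho_*$ with the following property. Let $\cT\subset\bZ^r$ be $s$-sparse with constant $C$. Let numbers $\rho_t\geq\rho_*$ satisfy $|t-t'|\geq M\rho_t$ for all distinct $t,t'\in\cT$. Then for any points $y_t\in X$ there is $x\in X$ with $\dist(\alpha^tx,y_t)\leq e^{-\rho_t}$ for all $t\in\cT$.
\end{proposition}

\begin{proof}
By compactness we may assume that $\cT$ is finite. For $D=1,2,4,\dots$, join the points of $\cT$ at distance less than $D$, and call the components \emph{$D$-clusters}. A $D$-cluster of diameter $L$ needs $\gg L/D$ balls of radius $D$ to cover it. Since $s<1$, its diameter is $O(D)$.

We attach a point $x_F\in X$ to each cluster $F$. For a singleton $\{t\}$ it is $\alpha^{-t}y_t$. Let $F$ be a $2D$-cluster that consists of at least two $D$-clusters. Let $\delta>0$ be small and put $M=4/\delta$. Every $t\in F$ has a neighbour within distance $2D$, so $\delta D>2\rho_t$.

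Cover $F$ by $N=O(\delta^{-s})$ balls of radius $\delta D$ centred in $F$, and put $h=(a+1)\delta D$. As $s<1$, we can fix $\delta$ so that $Nh\leq\epsilon_0D$. For large $\rho_*$ we also have $h\geq h_0(N)$. Apply Lemma \ref{glue} to the centres, assigning to each the point $x_{F'}$ of its $D$-cluster $F'$. Call the resulting point $x_F$. Each $t\in F'$ is within distance $\delta D$ of a centre in $F'$. Hence
\[\dist(\alpha^tx_F,\alpha^tx_{F'})\leq e^{a\delta D-h}=e^{-\delta D}.\]

Eventually $\cT$ is a single cluster, and we take $x=x_{\cT}$. The total error at $t$ is at most the sum of $e^{-\delta D}$ over the dyadic $D$ with $\delta D>2\rho_t$. This is less than $e^{-\rho_t}$.
\end{proof}

\section{Proof of the main results}

\subsection{Rigidity}

\begin{proof}[Proof of Theorem \ref{dichotomy}]
We first show that there are $\Pi,\delta,\rho_0$ such that, if $x$ is $(\Pi,\delta,\rho)$-clear with $\rho\geq\rho_0$, then $\{\alpha^nx:|n|<\rho\}$ is $\epsilon$-dense. If not, there are $(\Pi_j,1/j,\rho_j)$-clear points $x_j$, with $\Pi_j$ increasing to the set of all forms and $\rho_j\to\infty$, whose segments miss a fixed open ball. Let $Y\neq X$ be the set of points whose orbits miss this ball. Given $\Pi$, $\epsilon'$ and a large $\rho$, Lemma \ref{clear} yields $|n_j|\leq\rho_j/2$ such that $\alpha^{n_j}x_j$ is $(\Pi,\epsilon',\rho)$-clear. The limit points of this sequence lie in $Y$. So $Y$ is rich, contradicting Proposition \ref{rich}.

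Suppose now that (i) fails. Then every sufficiently large ball in $B(0,2R)$, of radius $\rho$ say, meets a $\Pi$-cell of $x$ of diameter at least $\delta\rho/2$. Apply Lemma \ref{tangent}, with single cells as blocks and $Ch$ in place of $h$. (If $Ch>R$ there is nothing to prove.) Outside $O((R/h)^s)$ balls of radius $h$, every $n\in B(0,R)$ has $B(n,Ch)$ inside a cell of some $\pi(x)$.

For such $n$, the point $\pi(\alpha^nx)$ has a lift whose coordinates are at most $e^{-cCh}$ where $\lambda_v\neq0$, and less than $\frac12$ elsewhere. By (A1), $\pi$ maps $V_0$ onto the sum of the $K_v$ with $\lambda_v=0$. So for large $C$, the point $\alpha^nx$ is at distance less than $e^{-h}$ from
\[Z_\epsilon=\bigcup_{\pi\in\Pi}\big(\ker\pi+\{w\in V_0:|w|\leq C\}\big).\]
This set has the required form. It is nowhere dense, since each $K$ has a place with $\lambda_v\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{structure}]
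\noindent{\bf Step 1.} We claim that for every closed invariant $Y$ there are an invariant finite union $Z'\subset Y$ of rational translates of invariant subtori, and $\eta,c>0$, with the following property. If $R$ is large and $\dist(\alpha^nx,Y)\leq\eta$ for all $|n|<R$, then
\begin{equation}\label{near}
\dist(\alpha^nx,Z')\leq e^{-cR}\qquad\text{for some }|n|<R.
\end{equation}
We use induction on $\dim X$. The cases $Y=X$ and $Y=\emptyset$ are trivial. Otherwise a small neighbourhood of $Y$ is not $\epsilon$-dense, for some $\epsilon$. Apply Theorem \ref{dichotomy} with $R/2$ in place of $R$, with $s<r$, and with $h=c_1R$ for small $c_1$. It gives $|n|<R/2$ such that $\alpha^nx$ is within $e^{-c_1R}$ of a point $x_*+x'$, where $x'\in H$. Here $x_*+H$ belongs to a finite list of rational translates of proper invariant subtori.

Choose $N$ such that $N\bZ^r$ fixes $x_*$. For $m\in N\bZ^r$ with $|m|\leq c_2R$, the point $\alpha^{n+m}x$ is within $e^{-c_1R/2}$ of $x_*+\alpha^mx'$. By compactness, if $\eta$ is small and $R$ is large, these $\alpha^mx'$ are as close as we like to $(Y-x_*)\cap H$. Apply the inductive hypothesis to this set and the action of $N\bZ^r$ on $H$. Translate the resulting sets by $x_*$ and take the union of their orbits. This gives $Z'$, and proves the claim.

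A rational point of $Y$ has a finite orbit, so it lies in $Z'$ by \eqref{near}. Rational points are dense in $Z'$. Hence $Z'=Z$, which proves (i).

\medskip\noindent{\bf Step 2.} Assume $Y\neq X$. Write $Z=\bigcup Z_i$, where $Z_i$ is the orbit of a rational translate of a proper invariant subtorus $H_i$. Choose a finite set $\Pi_i$ of forms that vanish on $Z_i$ and whose linear lifts have common kernel $\Lie H_i$. For $y\in Y$, let $\mathcal B$ consist of the blocks
\[\bigcap_{\pi\in\Pi_i}\Delta(\pi(w)),\qquad\text{where }w\in\bR^d\text{ and }y-w\in Z_i.\]
By \eqref{near}, every large ball of radius $\rho$ contains some $n$ with $\dist(\alpha^ny,Z)\leq e^{-c\rho}$. Then $B(n,c'\rho)$ lies in a member of $\mathcal B$. So Lemma \ref{tangent} applies around every lattice point, uniformly in $y$.

Conversely, suppose that $B(n,h)$ lies in the block given by $i$ and $w$. As $V_0=0$, the vector $\alpha^nw$ is within $O(e^{-ch})$ of $\Lie H_i$. So $\alpha^ny$ is within $O(e^{-ch})$ of $Z$, and lies in $U$ if $h\geq h_U$. Lemma \ref{tangent} now covers the part of $E(y,U)$ in any ball of radius $R$ by $O((R/D)^s)$ balls of radius $D$, for $h_U\leq D\leq R$. Smaller values of $D$ cost only a constant factor. This proves (ii).
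\end{proof}

\subsection{Sharpness}

\begin{proof}[Proof of Theorem \ref{converse}]
We may assume $s>0$. Write $d(n)=\dist(n,E)$, and let $\eta$ be small and $D_0$ large. Let $E'$ be a maximal $D_0$-separated subset of $E$. Let $\cN$ be a maximal subset of $\{n\in\bZ^r:d(n)\geq D_0\}$ in which distinct points satisfy $|t-t'|\geq\eta\min(d(t),d(t'))$. Every $n$ with $d(n)\geq D_0$ is then within distance $\eta d(t)$ of some $t\in\cN$.

Join $t,t'\in\cN$ if $|t-t'|<\frac12\max(d(t),d(t'))$. This graph has degree $O(\eta^{-r})$. So $\cN$ is a finite union of sets $\cN_1,\dots,\cN_k$, none of which contains an edge.

Each $\cT_l=E'\cup\cN_l$ is $s$-sparse, with a constant independent of $\eta$ and $D_0$. To see this, fix a ball of radius $R\geq D$. Its points with $d(t)\leq D$ are covered by $O((R/D)^s)$ balls of radius $D$. For $D\leq D'\leq4R$, its points with $D'<d(t)\leq2D'$ are $D'/2$-separated and within $2D'$ of $E$, so there are $O((R/D')^s)$ of them. At most one of its points has $d(t)>4R$. Now sum over dyadic $D'$.

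Let $M$ and $\rho_*$ be given by Proposition \ref{interp}, and take $\eta=1/(4aM)$. Put $\rho_t=d(t)/(2M)$ on $\cN_l$ and $\rho_t=D_0/(2M)$ on $E'$. Prescribe the value $0$ on $\cN_l$ and a fixed value $y_*\neq0$ on $E'$. For large $D_0$ the proposition gives a point $y_l\in X$ that realizes these values up to $e^{-\rho_t}$. Let
\[y=(y_1,\dots,y_k),\qquad Z_0=\bigcup_l\{x\in X^k:x_l=0\}.\]
If $|n-t|\leq\eta d(t)$ with $t\in\cN_l$, then $\dist(\alpha^ny_l,0)\leq e^{a\eta d(t)-\rho_t}$. Hence
\begin{equation}\label{decay}
\dist(\alpha^ny,Z_0)\leq e^{-d(n)/(8M)}\qquad\text{whenever }d(n)\geq D_0.
\end{equation}
On the other hand, $\alpha^ny$ stays outside a fixed neighbourhood $U$ of $Z_0$ for $n\in E'$. So $E(y,U)$ is at finite Hausdorff distance from $E$.

It remains to see that $Z\subset Z_0$. Suppose that a rational point of the orbit closure lies outside the invariant set $Z_0$. Then $\alpha^ny$ stays away from $Z_0$ on arbitrarily large balls of times. By \eqref{decay} these balls lie in a bounded neighbourhood of $E$. This is impossible, since $E$ is $s$-sparse with $s<1$.
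\end{proof}

\begin{proof}[Proof of Corollary \ref{cartan}]
Part (i) is the combination of Theorems \ref{structure} and \ref{converse}.

For (ii), let $\mu$ be such a measure, and let $U$ be an open neighbourhood of $Z$. Then
\[\mu(Y\setminus U)=\int\frac1N\#\{1\leq l\leq N:\alpha^{ln}y\notin U\}\,d\mu(y)\ll N^{s-1},\]
which tends to $0$.

For (iii), fix a non-zero $g\in\bZ^r$, and let $E$ be the set of non-empty finite sums of distinct vectors $4^ig$, $i\geq0$. It is $\frac12$-sparse. Take $y$ and $Z_0$ from the previous proof. Since $E$ is within bounded distance of $E'$ and $Z_0$ is invariant, the points $\alpha^ny$, $n\in E$, lie in a compact set disjoint from $Z_0$. Every set of finite sums belongs to an idempotent ultrafilter $\mathfrak u$ \cite[Lemma 5.11]{HS12}. The point $y'=\lim_{\mathfrak u}\alpha^ny$ satisfies $\lim_{\mathfrak u}\alpha^ny'=y'$, so it is recurrent. It lies outside $Z_0$, whereas all rational points of its orbit closure lie in $Z_0$. So this orbit closure is not homogeneous.
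\end{proof}

\begin{thebibliography}{BLMV09}

\bibitem[Ba75]{Ba75} A. Baker, \emph{Transcendental number theory}, Cambridge Univ. Press, 1975.

\bibitem[B83]{B83} D. Berend, \emph{Multi-invariant sets on tori}, Trans. Amer. Math. Soc. \textbf{280} (1983), 509--532.

\bibitem[BG06]{BG06} E. Bombieri and W. Gubler, \emph{Heights in Diophantine geometry}, Cambridge Univ. Press, 2006.

\bibitem[BLMV09]{BLMV09} J. Bourgain, E. Lindenstrauss, P. Michel and A. Venkatesh, \emph{Some effective results for $\times a\times b$}, Ergodic Theory Dynam. Systems \textbf{29} (2009), 1705--1722.

\bibitem[EL22]{EL22} M. Einsiedler and E. Lindenstrauss, \emph{Rigidity properties for commuting automorphisms on tori and solenoids}, Ergodic Theory Dynam. Systems \textbf{42} (2022), 691--736.

\bibitem[E84]{E84} J.-H. Evertse, \emph{On sums of $S$-units and linear recurrences}, Compositio Math. \textbf{53} (1984), 225--244.

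\bibitem[EF13]{EF13} J.-H. Evertse and R. Ferretti, \emph{A further improvement of the quantitative Subspace Theorem}, Ann. of Math. \textbf{177} (2013), 513--590.

\bibitem[FW94]{FW94} G. Faltings and G. W\"ustholz, \emph{Diophantine approximations on projective spaces}, Invent. Math. \textbf{116} (1994), 109--138.

\bibitem[F67]{F67} H. Furstenberg, \emph{Disjointness in ergodic theory, minimal sets, and a problem in Diophantine approximation}, Math. Systems Theory \textbf{1} (1967), 1--49.

\bibitem[F08]{F08} H. Furstenberg, \emph{Ergodic fractal measures and dimension conservation}, Ergodic Theory Dynam. Systems \textbf{28} (2008), 405--422.

\bibitem[GT12]{GT12} B. Green and T. Tao, \emph{The quantitative behaviour of polynomial orbits on nilmanifolds}, Ann. of Math. \textbf{175} (2012), 465--540.

\bibitem[HS12]{HS12} N. Hindman and D. Strauss, \emph{Algebra in the Stone--\v Cech compactification}, 2nd ed., De Gruyter, 2012.

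\bibitem[H95]{H95} B. Host, \emph{Nombres normaux, entropie, translations}, Israel J. Math. \textbf{91} (1995), 419--428.

\bibitem[Le53]{Le53} C. Lech, \emph{A note on recurring series}, Ark. Mat. \textbf{2} (1953), 417--421.

\bibitem[L22]{L22} E. Lindenstrauss, \emph{Recent progress on rigidity properties of higher rank diagonalizable actions and applications}, in Dynamics, geometry, number theory, Univ. Chicago Press, 2022, 362--425.

\bibitem[LW12]{LW12} E. Lindenstrauss and Z. Wang, \emph{Topological self-joinings of Cartan actions by toral automorphisms}, Duke Math. J. \textbf{161} (2012), 1305--1350.

\bibitem[M10]{M10} F. Maucourant, \emph{A nonhomogeneous orbit closure of a diagonal subgroup}, Ann. of Math. \textbf{171} (2010), 557--570.

\bibitem[MP99]{MP99} D. Meiri and Y. Peres, \emph{Bi-invariant sets and measures have integer Hausdorff dimension}, Ergodic Theory Dynam. Systems \textbf{19} (1999), 523--534.

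\bibitem[SW93]{SW93} K. Schmidt and T. Ward, \emph{Mixing automorphisms of compact groups and a theorem of Schlickewei}, Invent. Math. \textbf{111} (1993), 69--76.

\bibitem[W11]{W11} Z. Wang, \emph{Rigidity of commutative non-hyperbolic actions by toral automorphisms}, arXiv:1101.0321.

\bibitem[WW26]{WW26} Z. W. Wang and Y. Wei, \emph{Inhomogeneous bounded orbits of diagonal groups}, arXiv:2612.46066.

\bibitem[Y20]{Y20} H. Yu, \emph{Times two, three, five orbits on $\bT^2$}, arXiv:2009.00441.

\end{thebibliography}

\end{document}
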